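\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\np}[1]{\|#1\|_\psi}

\begin{document}

\begin{center}
{\Large\bf Golden Mean Exponent for Coupled Lattice\\[1mm] Kardar-Parisi-Zhang Equations}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\bigskip

\noindent\textbf{Abstract.} Nonlinear fluctuating hydrodynamics predicts that one-dimensional conserved modes which travel at different velocities and couple quadratically to each other, but not to themselves, relax with the dynamical exponent $(1+\sqrt5)/2$. We prove this value for coupled KPZ equations in the divergence free lattice discretization of Sasamoto and Spohn, for any number of modes and at fixed coupling. In the bosonic representation the velocity differences separate the momentum scales of successive generations of bosons. This turns the recursion for the exponent into a convergent scheme of upper and lower bounds.

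\section{Introduction}

In a one-dimensional system with one conserved field and a nonlinear current, correlations are expected to spread as $t^{1/z}$ with the Kardar-Parisi-Zhang exponent $z=3/2$ \cite{KPZ}. Fluids, anharmonic chains, and multi-lane lattice gases have several conserved fields, and then other exponents occur. Nonlinear fluctuating hydrodynamics \cite{vB,Sp} describes the normal modes $u^1,\dots,u^M$ of such a system by the coupled equations
\begin{equation}\label{cont}
\partial_t u^\alpha+\partial_x\Big(c_\alpha u^\alpha+\sum_{\beta,\gamma}G_{\alpha\beta\gamma}u^\beta u^\gamma-\partial_xu^\alpha+\sqrt2\,\xi^\alpha\Big)=0\,,
\end{equation}
where the velocities $c_\alpha$ are distinct and the $\xi^\alpha$ are independent space-time white noises. Mode coupling theory assigns the exponent $z_\alpha=3/2$ to a mode with $G_{\alpha\alpha\alpha}\neq0$. For the other modes it gives
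\begin{equation}\label{rule}
z_\alpha=\min\big\{1+1/z_\beta \,:\, G_{\alpha\beta\beta}\neq0\big\}\,,
\end{equation}
and $z_\alpha=2$ if the set is empty. This rule produces the ratios $2,\frac32,\frac53,\frac85,\dots$ of successive Fibonacci numbers. If no mode couples to itself and every mode couples to the square of another one, then all exponents equal the golden mean,
\begin{equation}\label{gold}
z=\tfrac12(1+\sqrt5)\,,\qquad 1+1/z=z\,.
\end{equation}
From now on $z$ denotes this number. The golden mean class was predicted for two modes by Spohn and Stoltz \cite{SpSt} and by Popkov, Schmidt, and Sch\"utz \cite{PSS}. The general rule is due to Popkov, Schadschneider, Schmidt, and Sch\"utz \cite{PSSS,PSSS2}. We refer to \cite{PSP} for a recent study of symmetries which enforce the golden mean.

Much less has been proved. For $M=1$ the exponent $3/2$ follows from the Cole-Hopf structure \cite{BQS}. The step from $2$ to $3/2$ in \eqref{rule} is established for harmonic chains with conservative noise, where the equations for the correlations close \cite{JKO,BGJ}. For nonlinear models the resolvent method of Landim, Quastel, Salmhofer, and Yau \cite{LQSY} bounds the divergence exponent of the Green-Kubo integral between $1/4$ and $1/2$, see \cite{BG} for a model with two conserved fields. In two dimensions the method can be iterated to identify logarithmic corrections \cite{Yau,CMT,Mo}. Doyon \cite{Do} derives one-sided bounds which reproduce the Fibonacci values, under assumptions on the clustering of dynamical correlations. To our knowledge the exponent \eqref{gold} has not been proved for any model.

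We start from the idea of Sasamoto and Spohn \cite{SS}. They discretize the scalar equation with a divergence free drift, so that a product Gaussian is stationary and the generator becomes a bosonic operator with a cubic vertex. They then obtain a recursion for the exponent by keeping only the diagonal part of the nested resolvents, an approximation which they leave uncontrolled. We show that for modes with different velocities the corresponding recursion can be controlled.

Assume that $G_{\alpha\beta\gamma}$ is symmetric in its three indices. This is the usual condition for white noise to be stationary for \eqref{cont}, see \cite{Sp,FH}. On the ring $\mathbb Z_N$, $N\geq3$, the coupled lattice KPZ equations are
\begin{equation}\label{sde}
\dd u^\alpha_j=\big(w^\alpha_{j-1}-w^\alpha_j+u^\alpha_{j+1}-2u^\alpha_j+u^\alpha_{j-1}\big)\dd t+\sqrt2\,\big(\dd W^\alpha_{j-1}-\dd W^\alpha_j\big)\,,
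\end{equation}
with independent standard Brownian motions $W_j^\alpha$ and currents
\begin{equation}\label{cur}
w^\alpha_j=\tfrac12c_\alpha(u^\alpha_j+u^\alpha_{j+1})+\tilde w^\alpha_j\,,\quad
\tilde w^\alpha_j=\tfrac13\sum_{\beta,\gamma}G_{\alpha\beta\gamma}\big(u^\beta_ju^\gamma_j+u^\beta_ju^\gamma_{j+1}+u^\beta_{j+1}u^\gamma_{j+1}\big)\,.
\end{equation}
The weak coupling limit of such systems is studied in \cite{BM}. Here $c$ and $G$ are fixed, of any size, and satisfy throughout
\begin{equation}\label{ass}
\begin{split}
&c_1,\dots,c_M\ \text{are distinct}\,,\qquad G_{\alpha\alpha\alpha}=0\ \text{for all }\alpha\,,\\
&\text{for every $\alpha$ there is a $\beta$ with }G_{\alpha\beta\beta}\neq0\,.
\end{split}
\end{equation}
For the stationary process with standard Gaussian marginals we consider the two-point function and the total current correlation,
\begin{equation}\label{SC}
S_\alpha(j,t)=\mathbb E\big(u^\alpha_j(t)u^\alpha_0(0)\big)\,,\qquad
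C_\alpha(t)=\sum_j\operatorname{Cov}\big(\tilde w^\alpha_j(t),\tilde w^\alpha_0(0)\big)\,,
\end{equation}
and set $\hat S_\alpha(k,t)=\sum_j\ee^{ikj}S_\alpha(j,t)$. We prove that for every $\varepsilon>0$ and every mode $\alpha$
\begin{align}
|k|^{-z+\varepsilon}&\leq\int_0^\infty\dd t\,|\hat S_\alpha(k,t)|^2\leq|k|^{-z-\varepsilon}\,,\label{main1}\\
\zeta^{-(2-z)+\varepsilon}&\leq\int_0^\infty\dd t\,\ee^{-\zeta t}C_\alpha(t)\leq\zeta^{-(2-z)-\varepsilon}\label{main2}
\end{align}
for small $k\neq0$ and small $\zeta>0$, uniformly in $N\geq k^{-2}$ and $N\geq1/\zeta$, respectively. Thus the relaxation time of a mode has exponent $z$, and the Green-Kubo integral diverges with exponent $2-z=0.3819\ldots$, both as predicted.

The bosonic representation is set up in Section \ref{s2}. In Section \ref{s3} we collect the resolvent inequalities and explain the mechanism behind \eqref{rule}. The iteration is carried out in Section \ref{s4}, and in Section \ref{s5} we deduce \eqref{main1} and \eqref{main2}. The last section concerns the scaling function, which our bounds do not determine.

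\section{The coupled lattice KPZ equations}\label{s2}

With $\partial^\alpha_j=\partial/\partial u^\alpha_j$, the generator of \eqref{sde} is $L=L_0+X$, where
\[
L_0=\sum_{j,\alpha}\big[(u^\alpha_{j+1}-2u^\alpha_j+u^\alpha_{j-1})\partial^\alpha_j+(\partial^\alpha_{j+1}-\partial^\alpha_j)^2\big]\,,\qquad
X=\sum_{j,\alpha}(w^\alpha_{j-1}-w^\alpha_j)\partial^\alpha_j\,.
\]
Let $\Phi(v)=\frac12\sum c_\alpha(v^\alpha)^2+\frac13\sum G_{\alpha\beta\gamma}v^\alpha v^\beta v^\gamma$ for $v\in\mathbb R^M$. By the symmetry of $G$,
\begin{align*}
\sum_\alpha(u^\alpha_{j+1}-u^\alpha_j)w^\alpha_j&=\Phi(u_{j+1})-\Phi(u_j)\,,\\
\partial_j^\alpha(w^\alpha_{j-1}-w^\alpha_j)&=\tfrac13\sum_\beta G_{\alpha\alpha\beta}(u^\beta_{j-1}-u^\beta_{j+1})\,.
\end{align*}
Summing over $j$, we see that $X$ conserves $|u|^2=\sum(u_j^\alpha)^2$ and is divergence free. In particular $L|u|^2$ is bounded above, and \eqref{sde} does not explode.

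Let $\mu$ be the standard Gaussian measure on $\mathbb R^{MN}$. It is reversible for $L_0$. Multiplying $X$ by a smooth cutoff function of $|u|^2$ preserves both properties of $X$, so the cutoff flow preserves $\mu$. By the Trotter formula and removal of the cutoff, $\mu$ is stationary for \eqref{sde}, and the adjoint semigroup on $L^2(\mu)$ is obtained by reversing the sign of $X$. By It\^o's formula, polynomials belong to the domains of both $L$ and $L^*$, and $L^*=L_0-X$ on them. We will need no further information on domains.

As in \cite{SS}, we identify $L^2(\mu)$ with the bosonic Fock space through $a^\alpha_j=\partial^\alpha_j$ and $a^{\alpha*}_j=u^\alpha_j-\partial^\alpha_j$. We use the Fourier transform $\sum_j\ee^{-ikj}f(j)$ with $k\in(2\pi/N)\mathbb Z$ modulo $2\pi$. We write $|k|$ for the distance to $2\pi\mathbb Z$ and $\int\dd k$ for $N^{-1}\sum_k$. An interval of length $\ell$ then has measure at most $\ell+1/N$.

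The total momentum $p$ is conserved. A \emph{state} of $n$ bosons is a sequence
\[
\sigma=\big((\alpha_1,k_1),\dots,(\alpha_n,k_n)\big)\,,\qquad k_1+\dots+k_n=p\,.
\]
The $n$-boson space at momentum $p$ consists of the symmetric functions of $\sigma$, with norm
\[
\|g\|^2=\sum_{\alpha_1,\dots,\alpha_n}\int\dd k_2\cdots\dd k_n\,|g(\sigma)|^2\,.
\]
Each such function represents a polynomial in $u$. We use the same norm for functions which are not symmetric and denote the orthogonal projection onto symmetric functions by $\Sym$. Scalar products are antilinear in the first argument.

In this representation
\begin{equation}\label{L}
L=-H_0+i\Omega+A-A^*\,,
\end{equation}
where $H_0$ and $\Omega$ are multiplication by
\[
H_0(\sigma)=\sum_{i=1}^n2(1-\cos k_i)\,,\qquad\Omega(\sigma)=\sum_{i=1}^nc_{\alpha_i}\sin k_i\,.
\]
To obtain $A$, insert $u=a+a^*$ in $\tilde w$. The constant from normal ordering drops out of $\tilde w_{j-1}-\tilde w_j$. Hence the nonlinear part of $X$ is a sum of three terms, which change the boson number by $+1$, $-1$, and $-3$. Call the first one $A$. Since $X$ is antisymmetric, the second is $-A^*$ and the third vanishes. In Fourier variables $A=in\sqrt{n+1}\,\Sym B$ on $n$ bosons, where $B$ splits the first boson,
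\begin{equation}\label{B}
(Bg)\big((\beta,q),(\gamma,k-q),\tau\big)=V(q,k-q)\sum_\alpha G_{\alpha\beta\gamma}\,g\big((\alpha,k),\tau\big)\,.
\end{equation}
Here $\tau$ stands for the remaining bosons, and
\begin{equation}\label{V}
\begin{split}
V(q,k-q)&=\tfrac13\big(2\sin k+\sin q+\sin(k-q)\big)\\
&=\tfrac23\sin\tfrac k2\,\big(2\cos\tfrac k2+\cos(q-\tfrac k2)\big)\,.
\end{split}
\end{equation}
Note that $|V(q,k-q)|\leq|k|$.

The adjoint of $B$ merges the first two bosons,
\begin{equation}\label{Bs}
(B^*_{12}h)\big((\alpha,k),\tau\big)=\sum_{\beta,\gamma}G_{\alpha\beta\gamma}\int\dd q\,V(q,k-q)\,h\big((\beta,q),(\gamma,k-q),\tau\big)\,.
\end{equation}
Let $B^*_{ij}$ merge the bosons $i$ and $j$ in the same way. Then for every function $h$ of $n+1$ bosons, symmetric or not,
\begin{equation}\label{As}
A^*\Sym h=-\frac{2i}{\sqrt{n+1}}\,\Sym\sum_{i<j}B^*_{ij}h\,.
\end{equation}

\section{Resolvent and relation to mode coupling theory}\label{s3}

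Fix $\zeta>0$, a frequency $\omega_0\in\mathbb R$, and a polynomial $f\neq0$ of total momentum $p$. We study
\[
\psi=(\zeta+i\omega_0-L)^{-1}f\,,\qquad\cE=\operatorname{Re}\langle f,\psi\rangle\geq\zeta\|\psi\|^2>0\,.
\]
Set
\[
H=\zeta+H_0\,,\qquad\omega=\Omega-\omega_0\,,\qquad T=i\omega+A-A^*\,.
\]
We call $\omega(\sigma)$ the \emph{detuning} of $\sigma$. On polynomials, $\zeta+i\omega_0-L$ equals $H-T$ and its adjoint equals $H+T$. The solution $\psi$ will be probed through the seminorm
\begin{equation}\label{semi}
\np r=\cE^{-1/2}\,|\langle\Sym r,\psi\rangle|\,.
\end{equation}
The following lemma takes the place of the variational formulas in \cite{LQSY}.

\begin{lemma}\label{lem1}
Let $r$ be a function of $n$ bosons and $g$ a symmetric function of $n$ bosons. Then
\begin{align}
\langle(H+T)g,\psi\rangle&=\langle g,f\rangle\,,\label{weak}\\
\np r&\leq\|H^{-1/2}r\|\,,\label{N1}\\
\np{Tg}&\leq\|H^{1/2}g\|\qquad\text{if }\langle g,f\rangle=0\,.\label{N2}
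\end{align}
\end{lemma}

\begin{proof}
\eqref{weak} holds since $g$ is in the domain of $L^*$. Let $D=\zeta+i\omega_0-L$. The hermitian form $\frac12(\langle\varphi,D\varphi'\rangle+\langle D\varphi,\varphi'\rangle)$ is nonnegative on the domain of $L$. Its values at $(g,g)$, $(g,\psi)$, and $(\psi,\psi)$ are $\langle g,Hg\rangle$, $\langle Hg,\psi\rangle$, and $\cE$. Schwarz's inequality gives $\np{Hg}\leq\|H^{1/2}g\|$. Taking $g=H^{-1}\Sym r$ yields \eqref{N1}, and combining with \eqref{weak} yields \eqref{N2}.
\end{proof}

From now on $a\lesssim b$ means $a\leq Cb$, and $a\asymp b$ means $a\lesssim b\lesssim a$. The constant may depend on $c$, $G$, the number of bosons, and the exponents $\theta,\eta,\varepsilon$ below. It does not depend on $N,\zeta,\omega_0,p$, or on momentum scales.

In \eqref{B} we call $\sigma=((\alpha,k),\tau)$ the \emph{parent}, $\sigma'=((\beta,q),(\gamma,k-q),\tau)$ the \emph{child}, and $(\alpha,\beta,\gamma)$ the \emph{channel}. In a fixed channel, integration over children is integration over parents and over $q$. One has $H(\sigma')\gtrsim k^2+q^2$. Also $\int\dd q\,k^2/(k^2+q^2)\lesssim|k|$, because a nonzero momentum is at least $2\pi/N$. Therefore
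\begin{equation}\label{split}
\|H^{-1/2}Ag\|^2\lesssim\langle g,\max_i|k_i|\,g\rangle\,.
\end{equation}
For merging, suppose that $|k_j|\leq R$ on the support of $h$, where $R\gtrsim1/N$, and let $F\geq0$ be a multiplication operator. Schwarz's inequality in \eqref{Bs} gives
\begin{equation}\label{merge}
\langle B^*_{ij}h,F\,B^*_{ij}h\rangle\lesssim R\,\sup(k^2F)\,\|h\|^2\,,
\end{equation}
where $k$ is the momentum of the merged boson and the supremum is over the support of $B^*_{ij}h$.

Splitting changes the detuning by
\[
\Delta=\omega(\sigma')-\omega(\sigma)=c_\beta\sin q+c_\gamma\sin(k-q)-c_\alpha\sin k\,.
\]
For $\beta=\gamma$ this is $2c_\beta\sin\frac k2\cos(q-\frac k2)-c_\alpha\sin k$. Let $c_*=\min_{\alpha\neq\beta}|c_\alpha-c_\beta|$. There is a $\kappa_0\in(0,\frac12)$ such that, for $|q|,|k-q|\leq\kappa_0$ and $k\neq0$,
\begin{align}
V(q,k-q)/k&\geq\tfrac12\,,\label{F0}\\
\tfrac12c_*|k|\leq|\Delta|&\lesssim|k|\qquad\text{if }\beta=\gamma\neq\alpha\,,\label{F1}\\
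|\partial_q\Delta|&\geq\tfrac12c_*\qquad\text{if }\beta\neq\gamma\,.\label{F2}
\end{align}
Since $G_{\alpha\alpha\alpha}=0$, every channel with nonzero coupling is of type \eqref{F1} or \eqref{F2}.

These estimates contain the heuristic argument for \eqref{rule}. If bosons of type $\beta$ decay at rate $|q|^{z_\beta}$, then by \eqref{F1} the channel $(\alpha,\beta,\beta)$ contributes a decay rate of order
\[
k^2\operatorname{Re}\int\frac{\dd q}{ik+|q|^{z_\beta}}\asymp|k|^{1+1/z_\beta}\,.
\]
By \eqref{F2}, channels with $\beta\neq\gamma$ contribute only at order $k^2$. The integral is dominated by $|q|\asymp|k|^{1/z_\beta}\gg|k|$. Hence a relative error $|q|^{-\theta}$ in the rate of the children costs only $|k|^{-\theta/z_\beta}$ in the rate of the parent. In the next section we prove this contraction, keeping all terms of $A$ and $A^*$.

\section{Bounds and iteration of the exponent}\label{s4}

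Let $\delta=c_*/16$. We need two settings, and in each we fix a minimal boson number $n_0$ and a minimal momentum scale $\kappa_*$.
\begin{itemize}
\item[(I)] $p\neq0$, $N\geq p^{-2}$, $\zeta>0$, and $|c_\alpha\sin p-\omega_0|\leq\delta|p|$. The vector $f$ is the normalized one-boson vector $e=N^{-1/2}\sum_j\ee^{ipj}u^\alpha_j$. We set $n_0=1$ and $\kappa_*=0$.
\item[(II)] $p=0$, $\omega_0=0$, and $1/N\leq\zeta\leq1$. The vector $f$ has two bosons and is supported on $\alpha_1=\alpha_2$. We set $n_0=2$ and $\kappa_*=\zeta^{1/z}$.
\end{itemize}
The \emph{scale} of a state is
\[
\kappa(\sigma)=\max\{\kappa_*,|k_1|,\dots,|k_n|\}\,,
\]
and the state is called \emph{resonant} if $|\omega|\leq\delta\kappa$. In both settings $f$ is supported on resonant states of $n_0$ bosons, and
\begin{equation}\label{facts}
\kappa^2\lesssim H\lesssim\zeta+\kappa^2\,,\qquad1/N\lesssim\kappa^z\,,\qquad\kappa_*^z\leq\zeta\,.
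\end{equation}
For (I) this uses $\kappa\geq|p|/n$.

\begin{theorem}\label{thm1}
In the settings {\rm(I)} and {\rm(II)}, for every $\theta>0$ and $n\geq n_0$,
\begin{align}
\np r^2&\lesssim\langle r,\kappa^{-z-\theta}r\rangle\,,\label{low}\\
\np{Ag}^2&\lesssim\langle g,(\kappa^z+\omega^2/\kappa)\,\kappa^{-\theta}g\rangle\label{up}
\end{align}
for all functions $r$ and all symmetric functions $g$ of $n$ bosons.
\end{theorem}

The first inequality says that a state of scale $\kappa$ decays at least at rate $\kappa^{z+\theta}$. The second says that, if its detuning is small, it decays at most at rate $\kappa^{z-\theta}$.

\begin{proof}
By \eqref{N1} and \eqref{facts}, inequality \eqref{low} holds with $\theta=2-z=z^{-2}$. By \eqref{N1} and \eqref{split}, inequality \eqref{up} holds with $\theta=z-1=1/z$. Both remain true if $\theta$ is increased. It therefore suffices to prove the following implication:
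\begin{quote}
If \eqref{low} and \eqref{up} hold for all $n\geq n_0$ with some $\theta\in(0,1/z]$, then they hold for all $n\geq n_0$ with every $\theta'>\theta/z$.
\end{quote}
Indeed, since $2/3>1/z$, we then reach $\theta=(2/3)^m/z$ for every $m$.

For $K\in\{4,2,1,\frac12,\dots\}$, the \emph{shell} $K$ is the set of states with $K/2<\kappa\leq K$. Suppose that one of the two inequalities holds for functions supported in a single shell, up to a power of $\log(8/K)$. Then the triangle and Schwarz inequalities give it for all functions, with any larger exponent. We may thus work in one shell.

\medskip\noindent
\emph{Step 1: Improvement of \eqref{low}.} Let $r$ be a function of $n\geq n_0$ bosons supported in the shell $K$. We claim that
\begin{equation}\label{claim1}
\np r^2\lesssim K^{-z-\theta/z}\|r\|^2\,.
\end{equation}
If $K$ exceeds a constant, or if $\zeta\geq(K/2)^z$, this follows from \eqref{N1}. So assume that $K$ is small, depending on $n$, and that $\zeta<(K/2)^z$. Then $\kappa=\max_i|k_i|$ on the shell. We treat the nonresonant and resonant parts of $r$ separately.

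If $r$ is supported on nonresonant states, set $h=\Sym r/(i\omega)$. Then $\langle h,f\rangle=0$ and
\[
\Sym r=Th-Ah+A^*h\,.
\]
We bound the first term by \eqref{N2}. For the other two we use \eqref{N1} with \eqref{split}, respectively with \eqref{merge} for $F=H^{-1}$ and $R=K$. This gives
\begin{equation}\label{nonres}
\np r^2\lesssim(\zeta+K^2+K)\|h\|^2\lesssim K^{-1}\|r\|^2\,,
\end{equation}
which is stronger than \eqref{claim1}.

Now let $r$ be supported on resonant states. Decompose $r$ according to the position and type of the first boson with maximal $|k_i|$. Permuting the arguments does not change $\np\cdot$. Hence we may assume that $\alpha_1=\alpha$ is fixed and $|k_1|\in(K/2,K]$ on the support of $r$.

Choose $\beta$ with $G_{\alpha\beta\beta}\neq0$, so that $\beta\neq\alpha$, and put
\[
Q=K^{1/z}\,.
\]
For small $K$ we have $4K\leq Q\leq\kappa_0/3$, and the interval $[Q,2Q]$ has measure $\asymp Q$ by \eqref{facts}. Define a function of $n+1$ bosons by
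\[
g\big((\beta,q),(\beta,k-q),\tau\big)=\frac{\mathbf 1_{[Q,2Q]}(q)}{v(k)}\,r\big((\alpha,k),\tau\big)\,,\qquad
v(k)=G_{\alpha\beta\beta}\int_Q^{2Q}\dd q\,V(q,k-q)\,,
\]
and by zero on all other states. By \eqref{F0}, $|v(k)|\asymp KQ$, so that
\begin{equation}\label{gnorm}
\|g\|^2\lesssim K^{-2}Q^{-1}\|r\|^2\,.
\end{equation}
On the support of $g$ we have $\kappa\asymp Q$ and $H\lesssim Q^z$. By \eqref{F1} and resonance of the parent, we also have $|\omega|\lesssim K=Q^z$.

Let $\bar g=\Sym g$ and write $A^*\bar g=i\omega\bar g+A\bar g-T\bar g$. Since $\bar g$ has more than $n_0$ bosons, it is orthogonal to $f$. Applying \eqref{low}, \eqref{up}, and \eqref{N2} to the three terms, in this order,
\begin{equation}\label{Asg}
\np{A^*\bar g}^2\lesssim\big(K^2Q^{-z-\theta}+(Q^z+K^2/Q)Q^{-\theta}+Q^z\big)\|g\|^2\lesssim Q^{z-\theta}\|g\|^2\,.
\end{equation}

On the other hand, $A^*\bar g$ is given by \eqref{As}. Merging the two new bosons yields
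\[
B^*_{12}g=r+r'\,,\qquad r'\big((\alpha',k),\tau\big)=\mathbf 1_{\alpha'\neq\alpha}\,\frac{G_{\alpha'\beta\beta}}{G_{\alpha\beta\beta}}\,r\big((\alpha,k),\tau\big)\,.
\]
Changing the type from $\alpha$ to $\alpha'$ changes the detuning by at least $c_*|k|/2>4\delta K$. Thus $r'$ is supported on nonresonant states of the shell $K$, and \eqref{nonres} gives $\np{r'}^2\lesssim K^{-1}\|r\|^2$.

Any other pair $\{i,j\}$ contains a boson of momentum at most $K$, and it leaves at least one of the two new bosons untouched. Hence $\kappa\asymp Q$ on the support of $B^*_{ij}g$. By \eqref{low} and \eqref{merge},
\begin{equation}\label{wrong}
\np{B^*_{ij}g}^2\lesssim KQ^{2-z-\theta}\|g\|^2=Q^{2-\theta}\|g\|^2\,.
\end{equation}
We solve \eqref{As} for $\Sym r$ and insert \eqref{gnorm}--\eqref{wrong}. The result is
\[
\np r^2\lesssim\big(Q^{z-\theta}K^{-2}Q^{-1}+K^{-1}\big)\|r\|^2\lesssim K^{-1-1/z-\theta/z}\|r\|^2\,.
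\]
Since $1+1/z=z$, this is \eqref{claim1}. Hence \eqref{low} holds with every exponent larger than $\theta/z$.

\medskip\noindent
\emph{Step 2: Improvement of \eqref{up}.} Let $\theta'>\theta/z$. Recall that $\theta/z\leq2-z$ and that \eqref{low} holds with exponent $2-z$. Together with Step 1, this allows us to fix an $\eta<\theta'$ with
\[
\theta/z\leq\eta\leq2-z
\]
such that \eqref{low} holds with exponent $\eta$.

Let $g$ be a symmetric function of $n\geq n_0$ bosons supported in the shell $K$. Decompose $Bg$ according to the channel and to the shell $Q$ of the child. Since $\kappa(\sigma')\geq\kappa(\sigma)/2$, only $Q\geq K/2$ occurs, and there are $O(\log(8/K))$ pieces. It suffices to show that each piece $r$ satisfies
\begin{equation}\label{claim2}
\np r^2\lesssim K^{z-\eta}\|g\|^2+K^{-1}\|\omega g\|^2\,.
\end{equation}
On the support of $r$ we have $|q|\leq Q$ and $|V|\leq|k|\leq K$. Thus
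\begin{equation}\label{rnorm}
\|r\|^2\lesssim K^2Q\,\|g\|^2\,.
\end{equation}

Two parts are covered by \eqref{N1}. If $Q>\kappa_0$, then $\np r^2\lesssim K^2\|g\|^2$. If $\beta=\gamma$, then the parents with $|\omega(\sigma)|\geq c_*|k|/4$ have $|V|\lesssim|\omega(\sigma)|$, and they contribute at most a constant times $Q^{-2}Q\,\|\omega g\|^2\lesssim K^{-1}\|\omega g\|^2$. We remove these parts. Then $Q\leq\kappa_0$, and if $\beta=\gamma$, \eqref{F1} gives $|\omega(\sigma')|\geq c_*|k|/4$ on what remains.

Let $\Gamma=\zeta+Q^z$ and
\[
m=\sup_\sigma\int\dd q\,\frac{V(q,k-q)^2}{\Gamma^2+\omega(\sigma')^2}\,,
\]
the integral being restricted to $\sigma'$ in the support of $r$. For $\beta=\gamma$ we use the lower bound on $|\omega(\sigma')|$ just stated. For $\beta\neq\gamma$ we use \eqref{F2} and $1/N\lesssim\Gamma$. This gives
\begin{equation}\label{m}
m\lesssim\frac{QK^2}{\Gamma^2+K^2}\quad(\beta=\gamma)\,,\qquad\qquad m\lesssim\frac{K^2}{\Gamma}\quad(\beta\neq\gamma)\,.
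\end{equation}
We claim that in both cases
\begin{equation}\label{m2}
\Gamma Q^{-\theta}m\lesssim K^{z-\theta/z}\,,\qquad Qm\lesssim K^{2/z}\,.
\end{equation}
For $\beta=\gamma$, the left hand sides are bounded by constants times
\[
K^2Q^{1-\theta}\min\{Q^{-z},K^{-1}\}\qquad\text{and}\qquad Q^2\min\{1,K^2Q^{-2z}\}\,.
\]
Both expressions are maximal at $Q=K^{1/z}$, where they equal the right hand sides of \eqref{m2}. For $\beta\neq\gamma$, the left hand sides are bounded by constants times $K^{2-\theta}$ and $K^{3-z}$. Then \eqref{m2} follows from
\begin{equation}\label{num}
2-\theta\geq z-\theta/z\,,\qquad3-z>2/z\,.
\end{equation}
Here the first inequality is equivalent to $\theta\leq1$, and the second to $z<5/3$, because $1/z=z-1$.

Split $r=r_0+r_1$, where $r_0$ is supported on $|\omega|\leq\Gamma$ and $r_1$ on $|\omega|>\Gamma$. Set $h=r_1/(i\omega)$ and $\bar h=\Sym h$. By the definition of $m$,
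\[
\|r_0\|^2\lesssim\Gamma^2m\,\|g\|^2\,,\qquad\|h\|^2\lesssim m\,\|g\|^2\,.
\]
We apply \eqref{low} to $r_0$ if $\zeta\leq Q^z$, and \eqref{N1} otherwise. In either case
\begin{equation}\label{t0}
\np{r_0}^2\lesssim\Gamma^{-1}Q^{-\theta}\|r_0\|^2\lesssim\Gamma Q^{-\theta}m\,\|g\|^2\,.
\end{equation}
Next, $\Sym r_1=T\bar h-A\bar h+A^*\bar h$, and $\bar h$ is orthogonal to $f$ since it has $n+1$ bosons. By \eqref{N2}, \eqref{up}, and \eqref{rnorm},
\begin{equation}\label{t1}
\np{T\bar h}^2+\np{A\bar h}^2\lesssim\Gamma Q^{-\theta}\|h\|^2+Q^{-1-\theta}\|r_1\|^2\lesssim\big(\Gamma Q^{-\theta}m+K^{2-\theta}\big)\|g\|^2\,.
\end{equation}
By \eqref{m2} and \eqref{num}, both \eqref{t0} and \eqref{t1} are $\lesssim K^{z-\theta/z}\|g\|^2\lesssim K^{z-\eta}\|g\|^2$.

It remains to bound $A^*\bar h$, which has $n$ bosons. We expand it by \eqref{As}, and use \eqref{low} with exponent $\eta$ and \eqref{merge} with $F=\kappa^{-z-\eta}$. Note that $k^2F\leq\kappa^{2-z-\eta}$, and that $0\leq2-z-\eta\leq1$.

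Merging the pair $\{1,2\}$ restores the momenta of the parent, so the result lies in the shell $K$. With $R=Q$ we obtain the bound $QK^{2-z-\eta}\|h\|^2$. For any other pair we may take $R=K$, and the result has $\kappa\leq2Q$. This gives $KQ^{2-z-\eta}\|h\|^2$, which is no larger up to a constant since $Q\geq K/2$. Therefore, by \eqref{m2},
\[
\np{A^*\bar h}^2\lesssim K^{2-z-\eta}\,Qm\,\|g\|^2\lesssim K^{2-z-\eta+2/z}\|g\|^2=K^{z-\eta}\|g\|^2\,.
\]
This proves \eqref{claim2}. As $\eta<\theta'$, inequality \eqref{up} holds with exponent $\theta'$.
\end{proof}

Dividing by the detuning is the familiar normal form step. Using the antisymmetric part of $L$ to pass to states with larger dissipation is in the spirit of hypocoercivity \cite{Vi}. Each round of the iteration involves one more boson. For a given $\theta$ only finitely many boson numbers enter, so the dependence of the constants on $n$ is harmless.

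\section{Two-point function and current correlation for large $t$}\label{s5}

With $e$ as in setting (I) one has $\hat S_\alpha(p,t)=\langle e,\ee^{tL}e\rangle$. Theorem \ref{thm1} thus controls the Laplace transform of $\hat S_\alpha$. Since the bounds are uniform in the frequency, they can be converted into statements in real time.

\begin{theorem}\label{thm2}
Assume that $G$ is symmetric and satisfies \eqref{ass}. For every $\varepsilon\in(0,\frac12)$ there is a constant $C$ such that, for all $\alpha$, all momenta $p\neq0$ with $N\geq p^{-2}$, and all $t\geq0$,
\begin{align}
\big|\ee^{-ic_\alpha t\sin p}\hat S_\alpha(p,t)-1\big|&\leq C\big(t\,|p|^{z-\varepsilon}\big)^{1/4}\,,\label{coh}\\
\int_0^\infty\dd s\,|\hat S_\alpha(p,s)|^2&\leq C\,|p|^{-z-\varepsilon}\,.\label{dec}
\end{align}
\end{theorem}

\begin{proof}
Take $f=e$. Since $A^*e=0$, equation \eqref{weak} with $g=e$ reads
\begin{equation}\label{one}
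1=(H-i\omega)\langle e,\psi\rangle+\langle Ae,\psi\rangle\,,
\end{equation}
where $H=\zeta+2(1-\cos p)$ and $\omega=c_\alpha\sin p-\omega_0$.

For \eqref{coh} choose $\omega_0=c_\alpha\sin p$. We take the real part of \eqref{one} and use \eqref{up} and $0<\cE\leq1/\zeta$. With $x=|p|^{z-\varepsilon}/\zeta$,
\[
1-\zeta\cE\leq p^2\cE+\cE^{1/2}\np{Ae}\lesssim x+x^{1/2}\,.
\]
The left hand side is at most $1$, so it is $\lesssim x^{1/2}$. Let $Y_t=\ee^{-i\omega_0t}e(u(t))$ and
\[
d(t)^2=\mathbb E|Y_t-Y_0|^2=2-2\operatorname{Re}\big(\ee^{-i\omega_0t}\hat S_\alpha(p,t)\big)\,.
\]
By stationarity $d(t)\leq d(s)+d(t-s)$. Squaring, averaging over $s\in[0,t]$, and choosing $\zeta=1/t$, we find
\[
d(t)^2\leq\frac4t\int_0^t\dd s\,d(s)^2\leq4\ee\,\zeta\int_0^\infty\dd s\,\ee^{-\zeta s}d(s)^2=8\ee\,(1-\zeta\cE)\lesssim\big(t|p|^{z-\varepsilon}\big)^{1/2}\,.
\]
The left hand side of \eqref{coh} equals $|\mathbb E\,\bar Y_0(Y_t-Y_0)|\leq d(t)$.

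For \eqref{dec} let $\zeta\leq p^2$ and regard $\cE$ as a function of $\omega_0$. If $|\omega|\leq\delta|p|$, then \eqref{low} gives
\[
\cE\leq\np e^2\lesssim|p|^{-z-\varepsilon}\,.
\]
If $|\omega|>\delta|p|$, we solve \eqref{one} for $\langle e,\psi\rangle$ and use \eqref{N1} and \eqref{split}, which hold at every frequency. Then
\[
\cE\leq\frac H{\omega^2}+\frac{|\langle Ae,\psi\rangle|}{|\omega|}\lesssim1+\cE^{1/2}|p|^{-1/2}\,,
\]
and hence $\cE\lesssim|p|^{-1}$.

Extend $\hat S_\alpha$ to negative times by complex conjugation. The Fourier transform of $\ee^{-\zeta|s|}\hat S_\alpha(p,s)$ is $2\cE(\omega_0)\geq0$, and its integral is $2\pi$. By Plancherel's theorem,
\[
\int_0^\infty\dd s\,\ee^{-2\zeta s}|\hat S_\alpha(p,s)|^2\leq\sup_{\omega_0}\cE\lesssim|p|^{-z-\varepsilon}\,.
\]
Now let $\zeta\to0$.
\end{proof}

By \eqref{coh}, $|\hat S_\alpha(p,t)|\geq\frac12$ up to a time of order $|p|^{-z+\varepsilon}$. Together with \eqref{dec}, and since $\varepsilon$ is arbitrary, this proves \eqref{main1}.

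In position space, a peak of unit mass and width $\ell$ has squared $\ell^2$-norm of order $1/\ell$. In this sense the peak of $S_\alpha$ has width $t^{1/z}$.

\begin{corollary}
For every $\varepsilon>0$, all sufficiently large $t$, and all $N\geq t^2$,
\[
t^{-1/z-\varepsilon}\leq\frac1t\int_0^t\dd s\sum_jS_\alpha(j,s)^2\leq t^{-1/z+\varepsilon}\,.
\]
\end{corollary}

\begin{proof}
The sum over $j$ equals $\int\dd p\,|\hat S_\alpha(p,s)|^2$. Apply Theorem \ref{thm2} with a small $\varepsilon'$ in place of $\varepsilon$. For the upper bound, use $|\hat S_\alpha|\leq1$ for $|p|\leq t^{-1/z}$ and \eqref{dec} for the other momenta. The result is $\lesssim t^{-(1-\varepsilon')/z}$. For the lower bound, let $p_1$ be a small constant times $t^{-1/(z-\varepsilon')}$. By \eqref{coh}, $|\hat S_\alpha(p,s)|\geq\frac12$ for $p_1/2\leq|p|\leq p_1$ and $s\leq t$, and these momenta have measure $\gtrsim p_1$.
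\end{proof}

We turn to the currents. The centered total current $J=N^{-1/2}\sum_j(\tilde w^\alpha_j-\mathbb E\tilde w^\alpha_j)$ is the two-boson vector
\[
J\big((\beta,q),(\gamma,-q)\big)=\tfrac{\sqrt2}3\,G_{\alpha\beta\gamma}\,(2+\cos q)
\]
of total momentum $0$, and
\[
\hat C_\alpha(\zeta)=\int_0^\infty\dd t\,\ee^{-\zeta t}C_\alpha(t)=\langle J,(\zeta-L)^{-1}J\rangle\,.
\]

\begin{theorem}\label{thm3}
Assume that $G$ is symmetric and satisfies \eqref{ass}. For every $\varepsilon>0$ there is a $\zeta_0>0$ such that, for all $\alpha$, all $\zeta\in(0,\zeta_0]$, and all $N\geq1/\zeta$,
\[
\zeta^{-(2-z)+\varepsilon}\leq\hat C_\alpha(\zeta)\leq\zeta^{-(2-z)-\varepsilon}\,.
\]
\end{theorem}

\begin{proof}
Write $J=J_{\rm d}+J_{\rm o}$, where $J_{\rm d}$ is the part with $\beta=\gamma$. By \eqref{ass}, $J_{\rm d}\neq0$. Since $V(q,-q)=0$, the operator $A^*$ annihilates all two-boson vectors of total momentum $0$.

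First take $f=J_{\rm d}$, which is setting (II), and let $K=\zeta^{1/z}$. By \eqref{low},
\[
\cE\leq\np{J_{\rm d}}^2\lesssim\int\dd q\,\max\{K,|q|\}^{-z-\theta}\lesssim K^{1-z-\theta}\,.
\]
For the lower bound let $g=J_{\rm d}\mathbf 1_{|q|\leq K}$. On its support $\omega=0$, $\kappa=K$, and $H\lesssim K^z$. Moreover $\langle g,f\rangle=\|g\|^2\asymp K$. By \eqref{weak}, \eqref{N1}, and \eqref{up},
\[
K\lesssim\cE^{1/2}\big(\np{Hg}+\np{Ag}\big)\lesssim\cE^{1/2}\big(K^{z-\theta}K\big)^{1/2}\,.
\]
Thus $\cE\gtrsim K^{1-z+\theta}$. Note that $K^{1-z}=\zeta^{-(2-z)}$.

Next take $f=J_{\rm o}$, if it is nonzero, again with $\omega_0=0$. Let $f_1=J_{\rm o}\mathbf 1_{\zeta<|q|\leq1}$ and $h=f_1/(i\omega)$, where now $\omega=(c_\beta-c_\gamma)\sin q$. At fixed $\beta,\gamma$, the function $h$ is odd in $q$ and $f$ is even, so $\langle h,f\rangle=0$. We have $f_1=Th-Ah$. By Lemma \ref{lem1} and \eqref{split},
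\begin{align*}
\cE\leq\np f^2&\lesssim\|H^{-1/2}(f-f_1)\|^2+\|H^{1/2}h\|^2+\|H^{-1/2}Ah\|^2\\
&\lesssim1+\int_{\zeta<|q|\leq1}\dd q\,\frac{\zeta+q^2+|q|}{q^2}\lesssim\log(2/\zeta)\,.
\end{align*}

The map $f\mapsto(\operatorname{Re}\langle f,(\zeta-L)^{-1}f\rangle)^{1/2}$ is a seminorm. Hence $\hat C_\alpha(\zeta)^{1/2}$ differs from the value of this seminorm at $J_{\rm d}$ by $O(\log^{1/2}(2/\zeta))$. Choosing first $\theta$ and then $\zeta_0$ small completes the proof.
\end{proof}

\section{Scaling limit}\label{s6}

Mode coupling theory predicts more than the exponent. In the frame moving with velocity $c_\alpha$ and on the scale $t^{1/z}$, the peak of $S_\alpha$ should converge to a stable density of index $z$, with explicit width and skewness \cite{SpSt,PSSS2}. Theorem \ref{thm2} shows that $t^{1/z}$ is the only power law scale on which such a limit can exist. We have not proved convergence, nor have we removed the $\varepsilon$ from the exponents.

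The reason is visible in the proof of Theorem \ref{thm1}. After $m$ rounds, a boson of momentum $k$ has been followed up to momenta of order $|k|^{z^{-m}}$, and there only the crude bounds \eqref{N1} and \eqref{split} are used. Momenta of order one are reached after about $\log\log(1/|k|)$ rounds. To find the amplitude along these lines, one would have to let the number of bosons grow with $1/|k|$ and retain the constants at each round.

We have also left open the finite Fibonacci ratios. They arise when some mode is diffusive or couples to itself. Step 1 then has to accommodate several exponents, and Step 2 needs a finer estimate, since \eqref{num} uses $z<5/3$. For a self-coupled mode, parent and children move with the same velocity. The lower bound in \eqref{F1} fails, and with it the separation of scales on which the iteration rests.

\begin{thebibliography}{99}

\bibitem{BQS} M. Bal\'azs, J. Quastel, and T. Sepp\"al\"ainen, Fluctuation exponent of the KPZ/stochastic Burgers equation, J. Amer. Math. Soc. \textbf{24} (2011), 683--708.

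\bibitem{vB} H. van Beijeren, Exact results for anomalous transport in one-dimensional Hamiltonian systems, Phys. Rev. Lett. \textbf{108} (2012), 180601.

\bibitem{BG} C. Bernardin and P. Gon\c{c}alves, Anomalous fluctuations for a perturbed Hamiltonian system with exponential interactions, Commun. Math. Phys. \textbf{325} (2014), 291--332.

\bibitem{BGJ} C. Bernardin, P. Gon\c{c}alves, and M. Jara, 3/4-fractional superdiffusion in a system of harmonic oscillators perturbed by a conservative noise, Arch. Ration. Mech. Anal. \textbf{220} (2016), 505--542.

\bibitem{BM} I. Butelmann and G.\,R. Moreno Flores, Scaling limit of stationary coupled Sasamoto-Spohn models, Electron. J. Probab. \textbf{27} (2022).

\bibitem{CMT} G. Cannizzaro, Q. Moulard, and F. Toninelli, Superdiffusive central limit theorem for the stochastic Burgers equation at the critical dimension, preprint (2025).

\bibitem{Do} B. Doyon, Diffusion and superdiffusion from hydrodynamic projections, J. Stat. Phys. \textbf{186} (2022), 25; arXiv:1912.01551.

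\bibitem{FH} T. Funaki and M. Hoshino, A coupled KPZ equation, its two types of approximations and existence of global solutions, J. Funct. Anal. \textbf{273} (2017), 1165--1204.

\bibitem{JKO} M. Jara, T. Komorowski, and S. Olla, Superdiffusion of energy in a chain of harmonic oscillators with noise, Commun. Math. Phys. \textbf{339} (2015), 407--453.

\bibitem{KPZ} M. Kardar, G. Parisi, and Y.-C. Zhang, Dynamic scaling of growing interfaces, Phys. Rev. Lett. \textbf{56} (1986), 889--892.

\bibitem{LQSY} C. Landim, J. Quastel, M. Salmhofer, and H.-T. Yau, Superdiffusivity of asymmetric exclusion process in dimensions one and two, Commun. Math. Phys. \textbf{244} (2004), 455--481.

\bibitem{Mo} Q. Moulard, Superdiffusive invariance principle for the two-dimensional asymmetric simple exclusion process, arXiv:2610.18847.

\bibitem{PSP} L. Paljk, J. Schmidt, and V. Popkov, Robust Golden Ratio universality as a consequence of a circulant symmetry, arXiv:2610.13842.

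\bibitem{PSSS} V. Popkov, A. Schadschneider, J. Schmidt, and G.\,M. Sch\"utz, Fibonacci family of dynamical universality classes, Proc. Natl. Acad. Sci. USA \textbf{112} (2015), 12645--12650.

\bibitem{PSSS2} V. Popkov, A. Schadschneider, J. Schmidt, and G.\,M. Sch\"utz, Exact scaling solution of the mode coupling equations for non-linear fluctuating hydrodynamics in one dimension, J. Stat. Mech. (2016), 093211.

\bibitem{PSS} V. Popkov, J. Schmidt, and G.\,M. Sch\"utz, Universality classes in two-component driven diffusive systems, J. Stat. Phys. \textbf{160} (2015), 835--860.

\bibitem{SS} T. Sasamoto and H. Spohn, Superdiffusivity of the 1D lattice Kardar-Parisi-Zhang equation, J. Stat. Phys. \textbf{137} (2009), 917--935.

\bibitem{Sp} H. Spohn, Nonlinear fluctuating hydrodynamics for anharmonic chains, J. Stat. Phys. \textbf{154} (2014), 1191--1227.

\bibitem{SpSt} H. Spohn and G. Stoltz, Nonlinear fluctuating hydrodynamics in one dimension: the case of two conserved fields, J. Stat. Phys. \textbf{160} (2015), 861--884.

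\bibitem{Vi} C. Villani, Hypocoercivity, Mem. Amer. Math. Soc. \textbf{202} (2009), no. 950.

\bibitem{Yau} H.-T. Yau, $(\log t)^{2/3}$ law of the two dimensional asymmetric simple exclusion process, Ann. of Math. \textbf{159} (2004), 377--405.

\end{thebibliography}

\end{document}
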